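\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\cov}{cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Accessible diffeomorphisms in infinite volume]{Recurrence, ergodicity and global-local mixing for accessible diffeomorphisms in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

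\begin{abstract}
We study accessible, volume-preserving, partially hyperbolic diffeomorphisms with nearly neutral center on non-compact manifolds, assuming neither periodicity nor a skew product structure. In the absence of drift, such a map is conservative and ergodic if Brownian motion on the manifold is recurrent, and totally dissipative otherwise. In the recurrent case we prove global-local mixing in the mean, with rates. In particular, accessible $\R$-extensions of Anosov diffeomorphisms with zero drift and time-one maps of geodesic flows on recurrent covers are stably ergodic. The proofs rest on showing that the dynamics satisfies a version of the energy inequality of the heat equation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Accessibility is the main source of ergodicity for partially hyperbolic systems. Grayson, Pugh and Shub \cite{GPS} used it to prove that the time-one map of the geodesic flow of a closed hyperbolic surface is \emph{stably ergodic}. Burns and Wilkinson \cite{BW} proved that, on a closed manifold, every accessible, center bunched, volume-preserving $C^2$ diffeomorphism is ergodic. When the volume is infinite, the Poincar\'e recurrence theorem fails, and one must first decide whether orbits come back at all.

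The answer is known in the presence of symmetry. Consider the skew product $F(x,t)=(Ax,t+f(x))$, where $A$ is an Anosov diffeomorphism and $f$ is aperiodic, has zero mean and takes values in $\R^k$. It behaves like a random walk, and it is ergodic exactly when $k\le2$; see Guivarc'h \cite{Gui}. Rees \cite{Ree} proved the same for geodesic flows on $\Z^k$-covers. In constant negative curvature, the Hopf--Tsuji--Sullivan theorem \cite{Sul} says that the geodesic flow is ergodic if and only if Brownian motion is recurrent. For versions in variable curvature, in terms of harmonic measures and of Poincar\'e series, see \cite{Kai,PPS}.

As for mixing, Lenci \cite{Len2} introduced \emph{global-local mixing}, which concerns the correlations between a bounded observable and an integrable one. Giulietti, Hammerlindl and Ravotti \cite{GHR1}, building on work of Dolgopyat \cite{Dol}, showed that accessibility gives rates of global-local mixing for $\R$-extensions. Asymptotics for the correlations of local observables are obtained in \cite{GHR2,CLM}. These proofs take a Fourier transform along the fibers. Dolgopyat and N\'andori \cite{DoNa} allow systems that are well approximated by periodic ones at infinity. For aperiodic Lorentz gases, Lenci \cite{Len1} showed that ergodicity reduces to recurrence.

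A uniformly small perturbation of a skew product, or of a geodesic flow, has no symmetry and is not asymptotically periodic. In this paper we show that accessibility suffices nevertheless. We consider accessible diffeomorphisms with nearly neutral center, of any dimension, on an arbitrary manifold of bounded geometry. Theorem~\ref{thm:dich} extends the Hopf--Tsuji--Sullivan dichotomy to these maps. Theorem~\ref{thm:stable} is the infinite volume version of the theorem of Grayson, Pugh and Shub; we know of no earlier stable ergodicity theorem in infinite volume that allows non-periodic perturbations. We also determine the wandering rate up to constants, and we prove quantitative global-local mixing in the mean.

\subsection{The method}
All these results come from Theorem~\ref{thm:main}. It says that, after smoothing at unit scale, the functions $g\circ F^n$ satisfy the analogue of
\[
\int_0^\infty\|\nabla e^{t\Delta}g\|_2^2\,dt\le\|g\|_2^2 .
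\]
There are two steps. First, accessibility implies that smooth functions of zero mean are controlled by divergences of stable and unstable vector fields. Second, Birkhoff sums of such divergences are sums of backward and forward martingales.

The second step is modelled on the decomposition of Lyons and Zheng \cite{LyZh} for reversible Markov processes, and it uses the projection method of Gordin and Hannan \cite{Gor,Han}. Our condition of zero drift is a form of Varadhan's sector condition \cite{Var}. The first step is the core of the paper. The difficulty is that the paths provided by accessibility may form a null set. We compensate for this with high regularity along the center and a blow-up argument in the style of Simon \cite{Sim}. Our cells are relatives of the juliennes of \cite{GPS,BW}, and the principle that accessibility creates homogeneity, and hence regularity, is central in Wilkinson's work \cite{Wil}.

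The results have two limitations. Near neutrality is an open condition, but it is much stronger than center bunching. Also, our mixing estimates are averaged over time, while those of \cite{GHR1}, in their periodic setting, hold at every time.

\subsection{Outline of the paper}
Section~\ref{sec:setup} contains the definitions and the statements. In Section~\ref{sec:main} we state the energy inequality and deduce the other theorems from it. Section~\ref{sec:mart} contains the martingale estimates. In Section~\ref{sec:charts} we construct charts adapted to long orbit segments. We use them in Section~\ref{sec:leaf} to bound derivatives along the invariant foliations, and in Section~\ref{sec:transport} to move test functions along $su$-paths. The proof is completed in Section~\ref{sec:proof}. Appendix~\ref{sec:app} verifies the hypotheses for the examples.

\section{Setup and main results}\label{sec:setup}

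Let $M$ be a complete connected Riemannian manifold of dimension $d$ with \emph{bounded geometry}: the injectivity radius is positive, and the curvature and each of its covariant derivatives are bounded. After rescaling, the injectivity radius exceeds $10$. We denote the volume by $\nu$ and write $\la g,h\ra=\int gh\,d\nu$. Functions are real-valued.

A $C^\infty$ diffeomorphism $F$ preserving $\nu$ is \emph{bounded} if $\sup_z d(z,Fz)<\infty$ and the derivatives of $F^{\pm1}$ of each order are bounded in normal coordinates. It is \emph{partially hyperbolic with rates} $(\lambda,\Lambda,\ep)$, where $\lambda<e^{-\ep}\le1<\Lambda$, if there is a continuous invariant splitting $TM=E^u\oplus E^c\oplus E^s$, with bounded projections $\pi^u,\pi^c,\pi^s$, such that for $n\ge0$
\begin{gather*}
\|DF^n|E^s\|+\|DF^{-n}|E^u\|\le C\lambda^n,\\
\|DF^{\pm n}\|\le C\Lambda^n,\qquad \|DF^{\pm n}|E^c\|\le Ce^{\ep n}.
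\end{gather*}
An \emph{$su$-path} is a concatenation of \emph{legs}, each contained in a leaf of the stable foliation $W^s$ or of the unstable foliation $W^u$. We say that $F$ is \emph{uniformly accessible} if, for some $N_0$, any two points at distance at most $10$ are joined by an $su$-path with at most $N_0$ legs of length at most $1$.

\begin{definition}
A bounded diffeomorphism $F$ is \emph{admissible} if it is uniformly accessible and partially hyperbolic with rates such that $\ep\le\ep_0(d,\lambda,\Lambda)$, where $\ep_0>0$ is the constant fixed in Section~\ref{sec:charts}. It is \emph{centered} if
\begin{equation}\label{eq:centered}
|\la\chi_1\circ F-\chi_1,\chi_2\ra|\le C\|\nabla\chi_1\|_2\|\nabla\chi_2\|_2
\qquad\text{for all }\chi_1,\chi_2\in C_c^\infty(M).
\end{equation}
\end{definition}

The condition on $\ep$ holds whenever the center grows subexponentially, and it survives uniformly $C^1$-small perturbations. Condition \eqref{eq:centered} expresses the absence of drift. On a cylinder it holds when the flux vanishes; see Lemma~\ref{lem:centered}. We call $M$ \emph{recurrent} or \emph{transient} according to the behavior of its Brownian motion.

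\begin{theorem}[Dichotomy]\label{thm:dich}
Let $F$ be admissible.
\begin{enumerate}
\item If $M$ is transient, then almost every orbit visits each compact set only finitely many times.
\item If $M$ is recurrent and $F$ is centered, then $F$ is conservative and ergodic.
\end{enumerate}
\end{theorem}

Recall that $M$ is recurrent if its volume grows at most quadratically \cite{Gri}. A regular cover of a closed manifold is recurrent exactly when the deck group is virtually $\Z^k$ with $k\le2$ \cite{VSC}.

\begin{theorem}[Stable ergodicity]\label{thm:stable}
Let $F_0$ be one of the following maps:
\begin{enumerate}
\item[(a)] an accessible skew product $F_0(x,t)=(Ax,t+f(x))$ on $M_0\times\R$, where $A$ is a smooth volume-preserving Anosov diffeomorphism of a closed connected manifold $M_0$ and $f$ is smooth with zero mean;
\item[(b)] the time-one map of the geodesic flow of a recurrent cover, regular or not, of a closed negatively curved manifold.
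\end{enumerate}
Then $F_0$ is centered, and every bounded centered diffeomorphism that is close enough to $F_0$ in the uniform $C^1$ topology is admissible, conservative and ergodic.
\end{theorem}

For the quantitative statements, fix a maximal $\frac12$-separated set $P\subset M$ and write $p\sim q$ if $d(p,q)\le2$. For $u\colon P\to\R$ and for a finite set $S\subset P$, let
\begin{gather*}
\E(u)=\sum_{p\sim q}|u(p)-u(q)|^2,\\
\Cp_N(S)=\inf\{\|u\|_{\ell^2}^2+N\E(u): u\text{ finitely supported},\ u|_S=1\}.
\end{gather*}
By a theorem of Kanai \cite{Kan}, $M$ is recurrent if and only if the graph $P$ is. In that case $\Cp_N(S)=o(N)$. In the transient case, $|u(p)|^2\le C_p\E(u)$ for all $u\in\ell^2(P)$. On $M_0\times\R^k$, with $M_0$ closed, $\Cp_N(\{p\})$ has order $\sqrt N$, $N/\log N$ and $N$ for $k=1$, $k=2$ and $k\ge3$ respectively.

\begin{theorem}[Wandering rate]\label{thm:wander}
Let $F$ be admissible and centered. There is $C$ such that, for every finite $S\subset P$ and every $N\ge1$, the set $K_S=\bigcup_{p\in S}B(p,3)$ satisfies
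\[
C^{-1}\Cp_N(S)\le\nu\Big(\bigcup_{n=0}^{N-1}F^{-n}K_S\Big)\le C\Cp_N(S).
\]
\end{theorem}

When the local observable has zero mean, we can allow every bounded global observable.

\begin{theorem}[Global-local mixing I]\label{thm:mix1}
Let $F$ be admissible and centered, let $p\in P$, and let $\psi\in C_c^\infty(M)$ have zero mean. There is $C$ such that, for all $\Phi\in L^\infty(\nu)$ and $N\ge1$,
\[
\frac1N\sum_{n=0}^{N-1}|\la\Phi\circ F^n,\psi\ra|^2\le C\|\Phi\|_\infty^2\frac{\Cp_N(\{p\})}{N}.
\]
\end{theorem}

Now let $M=M_0\times\R$, with $M_0$ closed, and let $\nu(M_0\times[0,1])=v_0$. We say that $\Phi$ has \emph{average} $\nu_{\rm av}(\Phi)$ if
\begin{equation}\label{eq:av}
\frac1{v_0t}\int_0^t\!\int_{M_0}\Phi\longrightarrow\nu_{\rm av}(\Phi)\qquad\text{as }t\to\pm\infty .
\end{equation}
We then set $\cov(\Phi\circ F^n,\psi)=\la\Phi\circ F^n,\psi\ra-\nu_{\rm av}(\Phi)\nu(\psi)$.

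\begin{theorem}[Global-local mixing II]\label{thm:mix2}
Let $F$ be an admissible centered diffeomorphism of $M_0\times\R$. If $\Phi$ is bounded, is uniformly continuous and has an average, and if $\psi\in L^1(\nu)$, then
\[
\frac1N\sum_{n=0}^{N-1}|\cov(\Phi\circ F^n,\psi)|^2\longrightarrow0 .
\]
The left-hand side is $O(N^{-a/7})$ if $\psi\in C_c^\infty(M)$, $\Phi$ is smooth with bounded derivatives, and the error in \eqref{eq:av} is $O(|t|^{-a})$ with $0<a\le1$.
\end{theorem}

\section{The main result}\label{sec:main}

\subsection{Statement of the main result}
Fix a smooth non-negative partition of unity $(\varphi_p)_{p\in P}$ with uniformly bounded derivatives, such that $\varphi_p$ is supported in $B(p,1)$ and $\varphi_p\ge1/C$ on $B(p,\frac12)$. Let $r=r(d,\lambda,\Lambda)$ be the integer in \eqref{eq:constants}. For $g\in L^1_{\rm loc}$, define the \emph{weak oscillation} and the \emph{local average} by
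\begin{gather*}
\omega_p(g)=\sup\{|\la g,\phi\ra|:\phi\in C^r_c(B(p,3)),\ \nu(\phi)=0,\ \|\phi\|_{C^r}\le1\},\\
\bar g(p)=\la g,\varphi_p\ra/\nu(\varphi_p).
\end{gather*}

\begin{theorem}[Energy inequality]\label{thm:main}
Let $F$ be admissible. There is $C$ such that
\begin{equation}\label{eq:energy}
\sum_{n\in\Z}\sum_{p\in P}\omega_p(g\circ F^n)^2\le C\|g\|_2^2\qquad\text{for all }g\in L^2(\nu).
\end{equation}
If $F$ is also centered, then for every finitely supported $u$ the function $\chi=\sum_pu(p)\varphi_p$ satisfies
\begin{equation}\label{eq:max}
\Big\|\max_{0\le n\le N}|\chi\circ F^n-\chi|\Big\|_2^2\le CN\E(u)\qquad\text{for all }N\ge1.
\end{equation}
\end{theorem}

We record three elementary bounds. Subtracting a multiple of $\varphi_p$ from $\phi$ gives
\begin{equation}\label{eq:elem1}
|\la g-\bar g(p),\phi\ra|\le C\omega_p(g)\|\phi\|_{C^r}\qquad\text{for }\phi\in C_c^r(B(p,3)).
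\end{equation}
Taking $\phi=\varphi_q$, we get $|\bar g(p)-\bar g(q)|\le C\omega_p(g)$ for $p\sim q$, and so
\begin{equation}\label{eq:elem2}
\E(\bar g)\le C\sum_p\omega_p(g)^2.
\end{equation}
Finally, let $\phi$ have zero mean and support in $B(p,T)$. Writing $\phi=\sum_q\phi\varphi_q$ and joining $q$ to $p$ in the graph, we obtain
\begin{equation}\label{eq:elem3}
|\la g,\phi\ra|\le C_T\|\phi\|_{C^r}\sum_{d(q,p)\le T+2}\omega_q(g).
\end{equation}

\subsection{Proof of Theorems \ref{thm:wander} and \ref{thm:mix1}}
Let $W=\bigcup_{n=0}^{N-1}F^{-n}K_S$. By \eqref{eq:energy}, there is $0\le n<N$ such that $g=\one_W\circ F^{-n}$ satisfies $\sum_p\omega_p(g)^2\le C\nu(W)/N$. The function $\bar g$ is finitely supported and equals $1$ on $S$, and $\|\bar g\|^2_{\ell^2}\le C\nu(W)$. By \eqref{eq:elem2}, $\Cp_N(S)\le C\nu(W)$.

Conversely, let $u$ be finitely supported with $u|_S=1$, and put $u^*(p)=\max_{d(q,p)\le4}|u(q)|$. Then $\|u^*\|_{\ell^2}\le C\|u\|_{\ell^2}$ and $\E(u^*)\le C\E(u)$, and $\chi=\sum u^*(p)\varphi_p$ is at least $1$ on $K_S$. On $W$, either $\chi\ge\frac12$ or $\max_{n\le N}|\chi\circ F^n-\chi|\ge\frac12$. By \eqref{eq:max}, $\nu(W)\le C(\|u\|_{\ell^2}^2+N\E(u))$. This proves Theorem~\ref{thm:wander}.

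Given $\Phi\in L^\infty$, let $g=\Phi\one_{F^{N-1}W}$. Then $g\circ F^n=\Phi\circ F^n$ on $K_S$ for $0\le n<N$, so \eqref{eq:energy} gives
\begin{equation}\label{eq:cacc}
\sum_{n=0}^{N-1}\sum_{p\in S}\omega_p(\Phi\circ F^n)^2\le C\|\Phi\|_\infty^2\Cp_N(S).
\end{equation}
The construction of $u^*$, with a larger radius, shows that $\Cp_N(S)\le C_{S,p}\Cp_N(\{p\})$. Theorem~\ref{thm:mix1} now follows from \eqref{eq:elem3}.\qed

\subsection{Proof of Theorem \ref{thm:dich}}
Let $M$ be transient. Then $|\bar g(p)|^2\le C_p\E(\bar g)$ for $g\in L^2$, so \eqref{eq:energy} and \eqref{eq:elem2} give $\sum_n|\la g,\varphi_p\circ F^n\ra|^2\le C_p\|g\|_2^2$. By duality,
\[
\Big\|\sum_{n=0}^{N-1}\varphi_p\circ F^n\Big\|_2^2\le C_pN.
\]
Expand the square, divide by $N$ and let $N\to\infty$. All terms are non-negative, so $\sum_{n\in\Z}\la\varphi_p\circ F^n,\varphi_p\ra<\infty$. Hence almost every orbit visits $B(p,\frac12)$ finitely many times. These balls cover $M$.

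Let $M$ be recurrent and $F$ centered. A wandering set $W\subset K_S$ satisfies $N\nu(W)\le C\Cp_N(S)=o(N)$, so $F$ is conservative. If $\Phi\in L^\infty$ is invariant, Theorem~\ref{thm:mix1} gives $\la\Phi,\psi\ra=0$ for all $\psi\in C_c^\infty$ of zero mean. Hence $\Phi$ is constant.\qed

\subsection{Proof of Theorem \ref{thm:mix2}}
We may assume that $\nu_{\rm av}(\Phi)=0$ and $\psi\in C_c^\infty$. We may also assume that $\Phi$ has bounded derivatives, because the heat semigroup approximates $\Phi$ uniformly and preserves \eqref{eq:av}. We write $t$ for the coordinate on $\R$.

Suppose that $\phi$ has zero mean and support in $\{|t|\le2s\}$, where $s\ge1$. Suppose also that $\|\phi\|_{C^r}$ and all the integrals $|\int_{\{t\le t_0\}}\phi\,d\nu|$ are at most $B$. By summation by parts, $\phi$ is a sum of functions of zero mean and $C^r$ norm at most $CB$, one in each slab $\{|t-i|\le2\}$, $i\in\Z$, $|i|\le 2s+2$. By \eqref{eq:elem3},
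\begin{equation}\label{eq:slab}
|\la g,\phi\ra|^2\le CB^2s\sum_{|t(p)|\le Cs}\omega_p(g)^2 .
\end{equation}

Let $\zeta_s=\zeta(t/s)$, where $\zeta$ is a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For small $\delta\ge N^{-1/4}$, set
\[
s_1=\delta^2\sqrt N,\qquad s_2=\delta^{-3}\sqrt N,\qquad \psi_1=\frac{\zeta_{s_1}}{\nu(\zeta_{s_1})},\qquad
I=1+\max_{|t|\le2s_2}\Big|\int_0^t\!\int_{M_0}\Phi\Big|.
\]
Write $\Phi\zeta_{s_2}=b\zeta_{s_2}+\phi$, with $\nu(\phi)=0$. Integration by parts gives $|b|\le CI/s_2$, and shows that \eqref{eq:slab} applies to $\phi$ with $B=CI$. We split the covariance into four terms.
\begin{enumerate}
\item By \eqref{eq:slab} and \eqref{eq:cacc}, the mean square of $\la\Phi\circ F^n,\psi-\nu(\psi)\psi_1\ra$ over $0\le n<N$ is at most $Cs_1\sqrt N/N=C\delta^2$.
\item Apply \eqref{eq:max} to a function $u$ that equals $1$ for $|t|\le s_2/2$, vanishes for $|t|\ge s_2-1$, and has $\E(u)\le C/s_2$. It shows that the points of $\{|t|\le2s_1\}$ which reach $\{|t|\ge s_2\}$ by time $N$ have measure at most $CN/s_2$. Hence $|\la(\Phi-\Phi\zeta_{s_2})\circ F^n,\psi_1\ra|\le CN/(s_1s_2)=C\delta$.
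\item We have $|\la b\zeta_{s_2}\circ F^n,\psi_1\ra|\le CI/s_2$.
\item By \eqref{eq:slab} and \eqref{eq:energy}, the mean square of $\la\phi,\psi_1\circ F^{-n}\ra$ is at most $CI^2s_2/(s_1N)=C\delta^{-11}(I/s_2)^2$.
\end{enumerate}
So the mean square of the covariance is at most $C\delta^2+C\delta^{-11}(I/s_2)^2$. For fixed $\delta$ we have $I/s_2\to0$, which proves the first claim. Under the extra assumptions $I/s_2\le CN^{-a/2}$, and we take $\delta=N^{-a/14}$.\qed

\subsection{Examples}
The \emph{flux} of a bounded diffeomorphism of $M_0\times\R$ is $\int(\one_{\{t>s\}}\circ F-\one_{\{t>s\}})\,d\nu$. It does not depend on $s$. For the skew product in Theorem~\ref{thm:stable}, it equals $\int f$.

\begin{lemma}\label{lem:centered}
The following bounded diffeomorphisms are centered:
\begin{enumerate}
\item compositions of bounded centered diffeomorphisms;
\item when $M$ is oriented, the time-one map of a $C^1$-bounded time-dependent vector field $X_t$ such that $\iota_{X_t}\nu=d\eta_t$, with $\eta_t$ uniformly bounded;
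\item diffeomorphisms of $M_0\times\R$ with zero flux.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:open}
Every bounded diffeomorphism that is uniformly $C^1$-close enough to a map $F_0$ as in Theorem~\ref{thm:stable} is admissible.
\end{lemma}

Both lemmas are proved in Appendix~\ref{sec:app}. The geodesic flow is the Reeb flow of a contact form $\alpha$, and $\iota_X(\alpha\wedge d\alpha^n)=d(\alpha\wedge d\alpha^{n-1})$, so its time-one map is centered. The unit tangent bundle of a recurrent cover is recurrent by \cite{Kan}. Theorem~\ref{thm:stable} therefore follows from Theorem~\ref{thm:dich}. Parts (1) and (2) of Lemma~\ref{lem:centered} give many centered perturbations that are neither periodic nor decaying at infinity.

\section{Atoms and martingales}\label{sec:mart}

From now on, $F$ is admissible and, without loss of generality, $\ep=\ep_0$. Fix $\gamma\in(0,1]$ with $\Lambda^\gamma\le e^\ep$, and let $D=N_0+20$.

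\begin{definition}
A \emph{stable atom} at $p\in P$ is a function $a$ such that $\|a\|_{C^\gamma}\le1$ and $a=\dv X$ in the sense of distributions, where $X$ is a continuous section of $E^s$ supported in $B(p,D)$ with $\|X\|_\infty\le1$. \emph{Unstable atoms} are defined using $E^u$. A finite sum $\sum_pc_pa_p$, where $a_p$ is an atom of either kind at $p$, is \emph{atomic of size} $\|c\|_{\ell^2}$.
\end{definition}

Let $\cN_p(g)$ be the supremum of $|\la g,a\ra|$ over all atoms at $p$. Accessibility enters only through the next proposition, whose proof occupies Sections~\ref{sec:charts}--\ref{sec:proof}.

\begin{proposition}[Weak Poincar\'e inequality]\label{prop:poincare}
There is $C$ such that $\sum_p\omega_p(g)^2\le C\sum_p\cN_p(g)^2$ for all $g\in L^2(\nu)$.
\end{proposition}

The other ingredient is the following.

\begin{proposition}\label{prop:mart}
If $a_0,\dots,a_N$ are atomic of sizes $s_0,\dots,s_N$, then
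\[
\Big\|\max_{n\le N}\Big|\sum_{i=0}^na_i\circ F^i\Big|\Big\|_2^2\le C\sum_{i=0}^Ns_i^2 .
\]
\end{proposition}

\begin{proof}
Separating the two kinds of atoms and reversing time, we may assume that all the atoms are stable. We build a filtration out of noisy observations of the orbit. For each $i\ge0$, choose a locally finite family of smooth functions $\chi_{i,b}\ge0$, with supports of diameter at most $\lambda^{i/2}$, such that
\[
\sum_b\chi_{i,b}^2=1,\qquad\sum_b|d\chi_{i,b}|^2\le C\lambda^{-i}.
\]
Given $z\in M$, let $O_{t,i}$, for $t\in\Z$ and $i\ge0$, be independent random labels, with $O_{t,i}=b$ having probability $\chi_{i,b}(F^tz)^2$. This defines a $\sigma$-finite extension of $(M,\nu)$. The map $F$ lifts to a measure-preserving map $\hat F$ with $O_{t,i}\circ\hat F=O_{t+1,i}$. The $\sigma$-algebras
\[
\mathcal F_n=\sigma(O_{t,i}:t-i\ge n)
\]
are $\sigma$-finite and decreasing, and $\hat F^{-1}\mathcal F_n=\mathcal F_{n+1}$. Let $\mathbb E_n$ be the conditional expectation with respect to $\mathcal F_n$.

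Let $a=\dv X$ be a sum of stable atoms of size $s$, and let $n\ge0$. The label $O_{0,n}$ is $\mathcal F_{-n}$-measurable and locates $z$ within $\lambda^{n/2}$. The balls $B(p,D+1)$ have bounded overlap, so
\[
\|a-\mathbb E_{-n}a\|_2\le C\lambda^{\gamma n/2}s .
\]
Next, take a finite non-empty set $J$ of indices $(t,i)$ with $t-i\ge n$. Given $z$, the corresponding labels take the value $o=(o_{t,i})$ with probability $q_o(z)^2$, where $q_o=\prod_J\chi_{i,o_{t,i}}\circ F^t$. Since $\sum_b\chi_{i,b}\,d\chi_{i,b}=0$, the cross terms vanish in
\[
\sum_o(Xq_o)^2=\sum_{(t,i)\in J}\sum_b|X(\chi_{i,b}\circ F^t)|^2
\le C\sum_{t\ge n}\sum_{i\le t-n}\lambda^{2t-i}|X|^2\le C\lambda^{2n}|X|^2 .
\]
For a finitely supported function $G$ of these labels, integration by parts and the Cauchy--Schwarz inequality give
\[
|\la a,G\ra|=\Big|2\int\sum_oG(o)\,q_o\,Xq_o\,d\nu\Big|\le C\lambda^n\|X\|_2\|G\|_2 .
\]
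Such functions are dense in $L^2(\mathcal F_n)$, so $\|\mathbb E_na\|_2\le C\lambda^ns$.

It follows that $a=\sum_{k\in\Z}\Delta_ka$, where $\Delta_k=\mathbb E_k-\mathbb E_{k+1}$ and $\|\Delta_ka\|_2\le C\lambda^{\gamma|k|/2}s$. For fixed $k$, the functions $(\Delta_ka_i)\circ\hat F^i=\Delta_{k+i}(a_i\circ F^i)$ form a sequence of reverse martingale differences. Apply Doob's $L^2$ inequality and sum over $k$.
\end{proof}

\section{Charts along orbit segments}\label{sec:charts}

\subsection{Standard facts and constants}
We write $W^s(z,T)$ for the ball of radius $T$ in the stable leaf of $z$. We use the H\"older regularity and the absolute continuity of the invariant foliations \cite{BrPe,HPS,PSW}, whose proofs need only uniform local bounds, in the following form. There is $\theta=\theta(\lambda,\Lambda)\in(0,1]$, valid for all small $\ep$, such that the projections $\pi^u,\pi^c,\pi^s$ are uniformly $\theta$-H\"older and
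\begin{equation}\label{eq:holder}
d(q',W^s(z,2))\le Cd(z,q)^\theta\qquad\text{if }q'\in W^s(q,1).
\end{equation}
Moreover, for measurable $h\ge0$,
\begin{equation}\label{eq:ac}
\int_{B(q,1)}\Big(\int_{W^s(z,5)}h\Big)d\nu(z)\le C\int_{B(q,6)}h\,d\nu .
\end{equation}
Here and below, every statement about $W^s$ has a counterpart for $W^u$, obtained by replacing $F$ with $F^{-1}$. Set
\begin{equation}\label{eq:constants}
K=\lceil6d/\theta\rceil,\qquad\beta=3K,\qquad r=2\beta+4,\qquad L=\lceil16\beta/|\log\lambda|\rceil .
\end{equation}

In an estimate about orbit segments of length $n$, the notation $X\lesssim Y$ means $X\le Ce^{\kappa\ep n}Y$. The constant $C$ may depend on $F$, but $\kappa$ depends only on $d,\lambda,\Lambda$. In particular $n\lesssim1$. A map is \emph{tame} if its derivatives of orders $1$ to $r+2$ are $\lesssim1$. Only finitely many exponents $\kappa$ will occur, and we choose $\ep_0$ so small that $\kappa\ep_0\le\theta/(20L)$ for all of them. Consequently,
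\begin{equation}\label{eq:tame}
e^{\kappa\ep n}\le e^{\theta m/10}\ \text{ if }n\le2Lm,\qquad
e^{\kappa\ep n}\le\lambda^{-l/16}\ \text{ if }n\le2l .
\end{equation}

\subsection{The charts}
Write $z_i=F^iz$ for points and $v_i=DF^iv$ for tangent vectors. For $j,k\ge0$ and $n=j+k$, let
\begin{gather*}
d_{j,k}(z,w)=\max_{-j\le i\le k}d(z_i,w_i),\qquad|v|_{j,k}=\max_{-j\le i\le k}|v_i|,\\
V_{j,k}(z)=\big|\det DF^{-j}|E^s_z\big|^{-1}\big|\det DF^k|E^u_z\big|^{-1}.
\end{gather*}
For $w$ with $d_{j,k}(z,w)<1$, define the coordinates
\[
\Xi_z^{j,k}(w)=(x,c,y)=\big(\pi^u\exp_{z_k}^{-1}w_k,\ \pi^c\exp_z^{-1}w,\ \pi^s\exp_{z_{-j}}^{-1}w_{-j}\big).
\]
They take values in the orthogonal sum of $E^u_{z_k}$, $E^c_z$ and $E^s_{z_{-j}}$. We denote by $B_T$ the ball of radius $T$ about the origin of a Euclidean space.

\begin{lemma}\label{lem:chart}
There are radii $\varrho_n$, with $\varrho_n^{-1}\lesssim1$, such that $\Xi_z^{j,k}$ has an inverse $\Gamma=\Gamma_z^{j,k}$ on $B_{\varrho_n}$ with the following properties.
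\begin{enumerate}
\item We have $\Gamma(0)=z$, and the maps $F^i\circ\Gamma$ are tame for $-j\le i\le k$. The image of $\Gamma$ contains the $d_{j,k}$-ball of radius $\varrho_n/C$ about $z$.
\item The logarithm of the Jacobian of $\Gamma$ is tame. This Jacobian and $V_{j,k}\circ\Gamma$ are within a constant factor of $V_{j,k}(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_i=\exp_{z_{i+1}}^{-1}\circ F\circ\exp_{z_i}$. Near the origin of $\prod_{i=-j}^kT_{z_i}M$, with the maximum norm, consider
\[
\mathcal G\big((\xi_i)\big)=\big((\xi_{i+1}-f_i(\xi_i))_{-j\le i<k},\ \pi^u\xi_k,\ \pi^c\xi_0,\ \pi^s\xi_{-j}\big).
\]
The derivatives of $\mathcal G$ are bounded independently of $n$. We invert $D\mathcal G(0)$ by solving for the stable component from time $-j$, the unstable one from time $k$, and the central one from time $0$. This gives $\|D\mathcal G(0)^{-1}\|\le Q:=C(n+1)e^{\ep n}$. By the inverse function theorem, $\mathcal G$ is injective on the ball of radius $1/(CQ)$, the image of this ball contains the ball of radius $1/(CQ^2)$, and the derivatives of order $\ell$ of the inverse are at most $CQ^{2\ell-1}$. Orbits correspond to the vanishing of the first group of entries, which proves (1).

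The change of variables from $(\xi_i)$ to $\xi_{-j}$ and the differences $\xi_{i+1}-f_i(\xi_i)$ has determinant $1$. Since $F$ preserves volume, the Jacobian of $\Gamma$ is the Jacobian of $\exp_{z_{-j}}$ divided by $|\det D\mathcal G|$. Its logarithm is tame, because $\partial\log|\det D\mathcal G|=\operatorname{tr}(D\mathcal G^{-1}\partial D\mathcal G)$ and the dimension is $(n+1)d\lesssim1$. At the origin the Jacobian is comparable to $V_{j,k}(z)$, since $D\Xi_z^{j,k}(z)$ is block diagonal. Finally, $|\log V_{j,k}(w)-\log V_{j,k}(z)|\le Cn\,d_{j,k}(z,w)^\theta$. So (2) holds after shrinking $\varrho_n$.
\end{proof}

In particular, for $\eta\le\varrho_n/C$, the $d_{j,k}$-ball of radius $\eta$ about $z$ has volume $\eta^dV_{j,k}(z)$, up to a factor $\lesssim1$. The next lemma allows us to change the boundary conditions. We write $E^{cu}=E^c\oplus E^u$ and $\pi^{cu}=\pi^c+\pi^u$.

\begin{lemma}\label{lem:linear}
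Let $\ell_-$ and $\ell_+$ be linear maps of norm at most $C$, defined on $T_{w_{-j}}M$ and $T_{w_k}M$. Suppose that their restrictions to $E^s$ and to $E^{cu}$, respectively, have inverses of norm at most $C$. If $n=j+k$ is large, then $|v|_{j,k}\lesssim|\ell_-v_{-j}|+|\ell_+v_k|$ for all $v\in T_wM$.
\end{lemma}

\begin{proof}
Let $a=|\pi^sv_{-j}|$ and $b=|\pi^{cu}v_k|$. Then $|v|_{j,k}\lesssim a+b$. Moreover, $a\le C|\ell_-v_{-j}|+Ce^{\ep n}b$ and $b\le C|\ell_+v_k|+C\lambda^na$. The claim follows because $\lambda^ne^{\ep n}\to0$.
\end{proof}

\subsection{Cells}
A \emph{level} is a large integer $m$. At level $m$ we always write
\[
\rho=e^{-m},\qquad k=Lm,\qquad\Psi_z^{j,k}(\xi)=\Gamma_z^{j,k}(\rho\xi),\qquad\Psi_z=\Psi_z^{k,k}.
\]
Thus $\lambda^k\le\rho^{16\beta}$, and by \eqref{eq:tame} a quantity $\lesssim1$ is at most $C\rho^{-\theta/10}$. The \emph{cell} of $z$ is $\Psi_z(B_{\rho^{-1/2}})$.

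\begin{lemma}\label{lem:transition}
Let $\Psi_z$ have level $m$ and let $\Psi'_w$ have level $m'\ge m$. Where their cells meet, the derivatives of $\Psi_z^{-1}\circ\Psi'_w$ of orders $1$ to $r+1$ are at most $Ce^{m-m'}$.
\end{lemma}

\begin{proof}
The map is $\rho^{-1}\Xi_z^{k,k}\circ\Gamma_w^{k',k'}(\rho'\,\cdot)$, and $\Xi_z^{k,k}\circ\Gamma_w^{k',k'}$ is tame. So the derivatives of order at least two are at most $C\rho'^{\,1.9}/\rho$, and it suffices to bound the first derivative at the origin. Let $v$ be the image of a unit vector under $D\Gamma_w^{k',k'}(0)$. Then $\pi^uv_k$, $\pi^cv$ and $\pi^sv_{-k}$ are bounded, and $|v|_{k,k}\le Ce^{\ep k}$. Since $d_{k,k}(z,w)\le C\rho^{2/5}$, H\"older continuity of the projections gives $|D\Xi_z^{k,k}v|\le C+C\rho^{2\theta/5}e^{\ep k}\le C$.
\end{proof}

For a function $\phi$ on $M$ and a locally integrable function $h$ on a Euclidean space, set
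\begin{gather*}
\|\phi\|_{m,\ell}=\sup_z\|\phi\circ\Psi_z\|_{C^\ell(B_1)},\\
|h|_{\ell,T}=\sup\Big\{\Big|\int h\sigma\Big|:\sigma\in C^\ell_c(B_T),\ \|\sigma\|_{C^\ell}\le1\Big\}.
\end{gather*}
Let $(\sigma_z)$ be a measurable family of functions supported in $B_T$, where $1\le T\le\rho^{-1/3}$. Its \emph{superposition} $\mathcal S\sigma$ is the density of the measure $\int(\Psi_z)_*(\sigma_z\,d\xi)\,d\nu(z)$, so that
\[
\la g,\mathcal S\sigma\ra=\int\la g\circ\Psi_z,\sigma_z\ra\,d\nu(z).
\]

\begin{lemma}\label{lem:super}
Let $\ell\le r$. Then $\|\mathcal S\sigma\|_{m,\ell}\le CT^d\sup_z\|\sigma_z\|_{C^\ell}$. Conversely, every $\phi\in C_c^\ell(M)$ equals $\mathcal S\sigma$ for a family supported in $B_{1/2}$ such that $\|\sigma_z\|_{C^\ell}\le C\|\phi\|_{m,\ell}$, and $\sigma_z=0$ unless the cell of $z$ meets the support of $\phi$.
\end{lemma}

\begin{proof}
If $w\in\Psi_z(B_T)$, then $\Psi_z(B_T)$ lies in the cell of $w$, so $z\in\Psi_w(B_{CT})$ by Lemma~\ref{lem:transition}. Thus the points $z$ that contribute at $w$ have measure at most $C(T\rho)^dV_{k,k}(w)$. The density of $(\Psi_z)_*d\xi$ is comparable to $\rho^{-d}V_{k,k}(w)^{-1}$, and its logarithm has bounded derivatives in the cell. The first claim follows from Lemma~\ref{lem:transition}.

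For the converse, let $\zeta\ge0$ be a radial bump function supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. Exchanging the roles of $z$ and $w$ above shows that $\mathcal S\zeta\ge1/C$. Take $\sigma_z=\zeta\cdot(\phi/\mathcal S\zeta)\circ\Psi_z$.
\end{proof}

\section{Derivatives along the leaves}\label{sec:leaf}

\subsection{A local norm}
Fix $g\in L^2(\nu)$ and a large integer $m_1$, to be chosen in Section~\ref{sec:proof}. The constants below depend on neither. Let $\Omega_p$ be the least number such that
\[
|\la g-\bar g(p),\phi\ra|\le e^{\beta(m-m_1)}\Omega_p\|\phi\|_{m,r}
\qquad\text{for all }m\ge m_1,\ \phi\in C_c^r(B(p,3)).
\]
Since $\|\phi\|_\infty\le\|\phi\|_{m,r}\le C\|\phi\|_{C^r}$, we have
\begin{equation}\label{eq:apriori}
\omega_p(g)\le C\Omega_p,\qquad\Omega_p\le C\|g\|_{L^2(B(p,3))}.
\end{equation}
Our goal is to bound $\Omega_p$ by a multiple of $\cN_p(g)$ plus a small multiple of the nearby $\Omega_q$. Fix $p$ and subtract $\bar g(p)$ from $g$, which changes none of these quantities. Set
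\[
\cN=\cN_p(g),\qquad\Omega(m)=e^{\beta(m-m_1)}\sum_{d(q,p)\le D+2}\Omega_q .
\]
As in \eqref{eq:elem3}, we have $|\la g,\phi\ra|\le C\Omega(m)\|\phi\|_{m,r}$ for $\phi$ supported in $B(p,D)$. From now on we work at a fixed level $m\ge m_1$. Because the norm involves all levels, a loss of derivatives costs only a constant.

\begin{lemma}\label{lem:loss}
If $\phi$ is supported in $B(p,D-1)$, then $|\la g,\phi\ra|\le C\Omega(m)\|\phi\|_{m,\beta+1}$. Consequently, for $1\le T\le\rho^{-1/3}$,
\begin{equation}\label{eq:local}
\int_{B(p,4)}|g\circ\Psi_z|_{\beta+1,T}\,d\nu(z)\le CT^d\Omega(m).
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\phi\|_{m,\beta+1}=1$, and write $\phi=\mathcal S\sigma$ as in Lemma~\ref{lem:super}. Using a mollifier with vanishing moments, decompose $\sigma_z=\sum_{i\ge0}\sigma_z^i$, where $\sigma_z^i$ is supported in $B_1$ and
\[
|\partial^\alpha\sigma_z^i|\le Ce^{i(|\alpha|-\beta-1)}\qquad\text{for }|\alpha|\le r .
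\]
Lemma~\ref{lem:transition} and the proof of Lemma~\ref{lem:super} give $\|\mathcal S\sigma^i\|_{m+i,r}\le Ce^{-(\beta+1)i}$. Hence $|\la g,\mathcal S\sigma^i\ra|\le Ce^{-i}\Omega(m)$, and we sum over $i$. For \eqref{eq:local}, apply the first claim to the superposition of functions that nearly realize $|g\circ\Psi_z|_{\beta+1,T}$.
\end{proof}

\subsection{Test fields}
A \emph{stable test field} at $z$ consists of an integer $0\le j\le k$ and a vector field $Y$, compactly supported in $B_{\rho^{-1/3}}$, such that $\|Y\|_{C^r}\le1$ and the field $X=(\Psi_z^{j,k})_*Y$ satisfies $|DF^kX|<\lambda^{k/2}$. Let
\[
R^s(z)=\sup|\la g\circ\Psi_z^{j,k},\dv Y\ra|,
\]
where the supremum is over all stable test fields at $z$. Define $R^u$ symmetrically, and let $R=R^s+R^u$.

\begin{proposition}\label{prop:R}
We have $\int_{B(p,D-3)}R\,d\nu\le\cR$, where
\[
\cR=C\rho^{-d-3}\big(\cN+\lambda^{k/8}\Omega(m)\big).
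\]
\end{proposition}

\begin{proof}
We treat $R^s$. There are $k+1\lesssim1$ values of $j$, so we may fix one of them. Let $(Y_z)$ be a measurable family of test fields for $z\in B(p,D-3)$. Let $X_z$ be the corresponding fields on $M$, and let $h_z$ be the density of $(\Psi_z^{j,k})_*d\xi$. We must bound $\la g,b\ra$, where
\[
b=\int\dv(h_zX_z)\,d\nu(z).
\]
We do so by correcting $b$ to a multiple of an atom.

Fix a smooth bundle $\hat E^s$, with bounded derivatives, that is uniformly close to $E^s$. Drop the index $z$, and let $y$ be the last coordinate of $\Xi_z^{j,k}$. For $l\ge k$, define vector fields $X_l$ and $X_\infty$ by
\[
dy(X_l)=dy(X_\infty)=dy(X),\qquad DF^lX_l\in\hat E^s,\qquad X_\infty\in E^s .
\]
Lemma~\ref{lem:linear} shows that $X_l$ is well defined and that $|X_l-X_\infty|_{j,l}\lesssim|DF^lX_\infty|\le C\lambda^l$. Put $X_{k-1}=X$ and $Z_l=X_l-X_{l-1}$ for $l\ge k$. We have $dy(Z_l)=0$. Modulo $\hat E^s$, the vector $DF^lZ_l$ equals $-DF^lX_{l-1}$, whose length is $\lesssim\lambda^{l/2}$. Hence, by Lemma~\ref{lem:linear},
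\[
|Z_l|_{j,l}\lesssim\lambda^{l/2}.
\]

Fix a point $w$ of the support and work in the chart $\Gamma_w^{j,l}$. There $X_l$ solves a linear system with tame coefficients, whose inverse has norm $\lesssim1$. The right-hand side $dy(X)$ has derivatives of order $i\le r$ of size $\lesssim\rho^{-i}$, and hence so does $X_l$. The same holds for $X_{l-1}$; when $l=k$, this is because the change of chart is tame in both directions. Interpolating between orders $0$ and $r$, we find that the derivatives of $Z_l$ of order $i\le r/2=\beta+2$ are $\lesssim\lambda^{l/4}\rho^{-i}$.

Now let $b_l=\int\dv(h_zZ_{z,l})\,d\nu(z)$. The points $z$ that contribute at $w$ lie in a $d_{j,k}$-ball of radius $\lesssim\rho^{2/3}$, whose volume is at most $V_{j,k}(w)$. Also $h_z\le C\rho^{-d}/V_{j,k}(w)$. By Lemma~\ref{lem:chart}(2),
\begin{equation}\label{eq:bl}
|D^i(b_l\circ\Gamma_w^{j,l})(0)|\lesssim\lambda^{l/4}\rho^{-d-1-i}\qquad\text{for }0\le i\le\beta+1 .
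\end{equation}
The function $b$ satisfies the same bound with $l=k$ and without the factor $\lambda^{l/4}$.

This has two consequences. First, $\|D\Xi_w^{j,l}\|\le C\Lambda^l$ and $\Lambda^{\gamma l}\lesssim1$. Interpolating between the supremum and the Lipschitz norms gives $\|b_l\|_{C^\gamma}\lesssim\lambda^{l/4}\rho^{-d-2}$ and $\|b\|_{C^\gamma}\lesssim\rho^{-d-2}$. Therefore
\[
b+\sum_{l\ge k}b_l=\dv\int h_zX_{z,\infty}\,d\nu(z)
\]
is a stable atom at $p$ multiplied by a number $\lesssim\rho^{-d-2}$.

Second, let $m'=\lceil l/L\rceil\ge m$. The map $\Xi_w^{j,l}\circ\Gamma_w^{k',k'}$ is tame, so \eqref{eq:bl} and Lemma~\ref{lem:transition} give $\|b_l\|_{m',\beta+1}\lesssim\lambda^{l/4}\rho^{-d-1}$. By the choice of $L$,
\[
\Omega(m')\le Ce^{\beta l/L}\Omega(m)\le C\lambda^{-l/16}\Omega(m).
\]
Lemma~\ref{lem:loss} and \eqref{eq:tame} now give $|\la g,b_l\ra|\le C\lambda^{l/8}\rho^{-d-1}\Omega(m)$. Summing over $l\ge k$ completes the proof.
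\end{proof}

\section{Transport along $su$-paths}\label{sec:transport}

\subsection{Center profiles}
Fix smooth radial probability densities $\zeta^u(x)$ and $\zeta^s(y)$, supported in the unit balls. The \emph{profile} of $g$ at $z$ is the function on $E^c_z$ given by
\[
G_z(c)=\int g\circ\Psi_z(x,c,y)\,\zeta^u(x)\zeta^s(y)\,dx\,dy
\]
for $|c|\le\rho^{-1/3}$, and by zero elsewhere.

We will use the following fact, which is proved by integrating in one variable at a time. Let a function be supported in a cube of side $T\ge1$, and suppose that its integral in some group of variables vanishes identically. Then it is the divergence, in those variables, of a field supported in the same cube whose $C^r$ norm is at most $CT^d$ times that of the function.

\begin{lemma}\label{lem:marginal}
Let $\sigma$ be supported in a ball $B_T$ with $T\lesssim1$, and let $\psi(c)=\int\sigma\,dx\,dy$. Then $|\la g\circ\Psi_z,\sigma\ra-\la G_z,\psi\ra|\lesssim R(z)\|\sigma\|_{C^r}$.
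\end{lemma}

\begin{proof}
Write $\sigma-\zeta^u\psi\zeta^s=\dv_yY+\dv_xY'$. By symmetry, it suffices to show that $Y/\|Y\|_{C^r}$ is a stable test field. Let $v$ be a vector with $dx(v)=dc(v)=0$ and $|v|_{k,k}\lesssim1$. Then $|\pi^sv|$ and $|\pi^uv|$ are $\lesssim\lambda^k$. Since $dc(v)=0$, so is $|\pi^cv|$. Hence $|\pi^cv_k|$ and $|\pi^sv_k|$ are $\lesssim\lambda^k$. Since $dx(v)=0$, we conclude that $|v_k|\lesssim\lambda^k$.
\end{proof}

\begin{definition}
Let $A\colon E_z^c\to E^c_{z'}$ be an affine map whose linear part $H$ satisfies $\|H^{\pm1}\|\le C$. We say that $z$ is \emph{linked} to $z'$ by $A$ at \emph{cost} $e$ if the following holds on balls $B_T$ with $T\lesssim1$. There is a random embedding $\Theta\colon B_T\to E^c_{z'}$, with $\|\Theta-A\|_{C^{r+1}}\le C\rho^{\theta/2}$, such that
\[
|\la G_z,\psi\ra-\la G_{z'},\cT\psi\ra|\le e\|\psi\|_{C^r}\qquad\text{for all }\psi\in C_c^r(B_T).
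\]
Here $\cT\psi$ is the expectation of the push-forward density $\Theta_*\psi$.
\end{definition}

The operator $\cT$ preserves integrals, and
\begin{equation}\label{eq:T}
\|\cT\psi\|_{C^r}\le C\|\psi\|_{C^r},\qquad\|\cT\psi-A_*\psi\|_{C^{r-1}}\le C\rho^{\theta/2}\|\psi\|_{C^r}.
\end{equation}
All our links will have $|A(0)|\lesssim1$. A bounded number of them can be composed: the affine maps compose, and the costs add up to a constant factor. Only the constants $C$ deteriorate in this process. This is why $\ep_0$ does not depend on $N_0$.

For nearby points, let $Q_{z,z'}=D(\exp_{z'}^{-1}\circ\exp_z)(0)$. When $d(z,z')\lesssim\rho$, define
\[
A_{z,z'}(c)=\pi^c\big(\rho^{-1}\exp_{z'}^{-1}z+Q_{z,z'}c\big).
\]
For three such points, $A_{w,z'}\circ A_{z,w}$ differs from $A_{z,z'}$ by $\lesssim\rho^\theta$ on balls of radius $\lesssim1$, because $\pi^c$ is H\"older.

\begin{lemma}\label{lem:step}
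\begin{enumerate}
\item If $d_{0,k}(z,z')\lesssim\rho$, then $z$ is linked to $z'$ by $A_{z,z'}$ at cost $\lesssim R(z)+R(z')$.
\item If $z'\in W^s(z,3)$, then $z$ is linked to $z'$ by a linear map at cost
\[
\lesssim R(z)+R(z')+\rho^{-d-1}\int_{W^s(z,5)}R.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose points $z=z^0,\dots,z^I=z'$ with $d_{0,k}(z^i,z^{i+1})\lesssim\rho$. In case (1), take $I=1$. In case (2), take $I\le C/\rho$ and choose the intermediate points in a chain of leaf balls of radius $\rho$, in such a way that $R(z^i)\le C\rho^{-d}\int_{W^s(z,5)}R$. In both cases $d(z^i_k,z'_k)\lesssim\rho$. Let
\[
\Pi=\rho^{-1}\pi^{cu}\circ\exp_{z'_k}^{-1}\circ F^k .
\]
For $w=z^i$ and $0\le j\le k$, consider the map $(x,c,y)\mapsto(\Pi\Psi_w^{j,k}(x,c,y),y)$ on $B_{\rho^{-1/3}}$. Its value at the origin and its derivative are $\lesssim1$. So is the inverse of its derivative, by Lemma~\ref{lem:linear}. Its higher derivatives are $\lesssim\rho$. Hence $(\Pi,y)$ are coordinates in the chart $\Psi_w^{j,k}$, their range contains the balls of radius $\lesssim1$, and the change of coordinates is tame in both directions.

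Let $\|\psi\|_{C^r}\le1$. Let $\mu=(\Psi_z)_*(\zeta^u\psi\zeta^s\,d\xi)$, and let $\sigma$ be the density of $\Pi_*\mu$. Let $\mu_w^j$ be the measure with density $\sigma\otimes\zeta^s$ in the coordinates $(\Pi,y)$ of the chart $\Psi_w^{j,k}$. Consider the sequence
\[
\mu,\ \mu_z^k,\ \mu_z^{k-1},\dots,\ \mu_z^0,\ \mu_{z^1}^0,\dots,\ \mu_{z'}^0,\ \mu_{z'}^1,\dots,\ \mu_{z'}^k .
\]
The charts of two consecutive terms are related by maps that are tame in both directions. In either chart, say $\Psi_w^{j,k}$, the two measures have densities whose $C^r$ norms and radii of support are $\lesssim1$. They have the same image under $\Pi$, so their difference is the divergence of a field of $C^r$ norm $\lesssim1$ tangent to the fibers of $\Pi$. A vector $v$ tangent to such a fiber satisfies $|v_k|\le C|\pi^sv_k|\le C\lambda^k|v|$. Thus the field is a stable test field multiplied by a number $\lesssim1$, and the two integrals of $g$ differ by $\lesssim R(w)$.

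Adding these errors and applying Lemma~\ref{lem:marginal} to $\mu^k_{z'}$ gives the stated costs. Here $\Theta(c)$ is the component $c'$ of the solution $(x',c')$ of
\begin{equation}\label{eq:match}
\Pi\Psi_{z'}(x',c',y')=\Pi\Psi_z(x,c,y),
\end{equation}
where $x,y,y'$ are independent with densities $\zeta^u,\zeta^s,\zeta^s$.

It remains to identify $\Theta$. Its higher derivatives are $\lesssim\rho$, so a uniform approximation suffices. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\rho^{-1}\exp_{w_k}^{-1}F^k\Psi_w^{j,k}(x,c,y)=x+DF^kc+DF^{j+k}y,
\end{equation}
with an error $\lesssim\rho$ on balls of radius $\lesssim1$. Taking central components in \eqref{eq:match}, we get $|\Theta(c)-v-H_kc|\lesssim\rho^\theta$, where
\[
v=DF^{-k}\pi^c\Pi(z),\qquad H_i=DF^{-i}\circ\pi^c\circ Q_{z_i,z'_i}\circ DF^i|E_z^c .
\]
Since $F$ is uniformly $C^2$ and $\pi^c$ commutes with $DF$,
\[
\|H_{i+1}-H_i\|\le Ce^{2\ep i}d(z_i,z_i').
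\]

In case (1), this gives $\|H_k-H_0\|\lesssim\rho$. Formula \eqref{eq:taylor} in the chart $\Psi_{z'}^{0,k}$ gives $|v-\rho^{-1}\pi^c\exp_{z'}^{-1}z|\lesssim\rho$. Hence $\Theta$ is close to $A_{z,z'}$.

In case (2), we have $|v|\lesssim\lambda^k/\rho$. The map $H_i$ is defined from some bounded index on, and the differences are summable, so $\|H_k\|\le C$. Exchanging $z$ and $z'$ gives a bounded map $H_k'$ with $\|H_k'H_k-\mathrm{Id}\|\lesssim\lambda^{\theta k}$. Hence $\|H_k^{-1}\|\le C$.
\end{proof}

\subsection{Nearby points}
Two points at distance about $\rho$ may have unrelated pasts and futures. We link them through a point that has the past of one and the future of the other.

\begin{lemma}\label{lem:near}
On the pairs $z,z'\in B(p,D-4)$ with $d(z,z')\le m\rho$, there is a symmetric function $e(z,z')\ge R(z)$, with $\iint e\le\cR$, such that $z$ is linked to $z'$ by $A_{z,z'}$ at cost $\lesssim e(z,z')$.
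\end{lemma}

\begin{proof}
The discs $x\mapsto\Gamma_z^{k,0}(x,0,0)$ and $(c,y)\mapsto\Gamma_{z'}^{0,k}(0,c,y)$ are tame. Their derivatives at the origin are the inclusions of $E^u_z$ and of $E^c_{z'}\oplus E^s_{z'}$. So they meet at parameters of size at most $Cm\rho$. Hence, for a suitable $\eta\lesssim\rho$, the set
\[
W(z,z')=\{w:d_{k,0}(z,w)\le\eta,\ d_{0,k}(w,z')\le\eta\}
\]
contains a $d_{k,k}$-ball of radius $\rho$. It follows that $\rho^dV_{k,k}(w)\lesssim\nu(W(z,z'))$ for each $w\in W(z,z')$. On the other hand, for fixed $w$, the pairs with $w\in W(z,z')$ have measure
\[
\lesssim\rho^{2d}V_{k,0}(w)V_{0,k}(w)=\rho^{2d}V_{k,k}(w).
\]
Let $e(z,z')$ be the sum of $R(z)$, $R(z')$ and the averages of $R$ over $W(z,z')$ and $W(z',z)$. Fubini's theorem and Proposition~\ref{prop:R} give $\iint e\lesssim\rho^d\cR$, so $\iint e\le\cR$ for large $m$.

Choose $w\in W(z,z')$ at which $R$ does not exceed its average. Link $z$ to $w$ by the unstable version of Lemma~\ref{lem:step}(1), and $w$ to $z'$ by the stable version.
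\end{proof}

\subsection{Good points}
For $z\in B(p,D-5)$, let $E(z)=\int_{B(z,m\rho)}e(z,z')\,d\nu(z')$. Then $\int E\,d\nu\le\cR$ and $R(z)\le C\rho^{-d}E(z)$. Call $z$ \emph{good} if $E(z)\le\rho^{-K}\cR$. The points that are not good have measure at most $\rho^K$, so every ball of radius $\rho^2$ contains good points.

\begin{proposition}\label{prop:link}
Let $z,z'\in B(p,5)$ be good. Then $z$ is linked to $z'$ by a linear map at cost $\rho^{-2K}\cR$. If $d(z,z')\le m\rho/2$, then $z$ is also linked to $z'$ by $A_{z,z'}$ at the same cost.
\end{proposition}

\begin{proof}
For the second claim, choose $z''\in B(z,\rho)$ such that
\[
e(z,z'')+e(z'',z')\le C\rho^{-d}(E(z)+E(z')),
\]
and apply Lemma~\ref{lem:near} twice. The cost is $\lesssim\rho^{-K-d}\cR$. This argument works for good points anywhere in $B(p,D-5)$.

For the first claim, join $z$ to $z'$ by an $su$-path with at most $N_0$ legs of length at most $1$. Consider one leg, say a stable leg from $q$ to $q'$. By \eqref{eq:ac}, there is $w\in B(q,\rho^{3/\theta})$ such that
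\[
E(w)+\int_{W^s(w,5)}(R+E)\le C\rho^{-3d/\theta}\cR .
\]
By \eqref{eq:holder}, the set $W^s(w,3)\cap B(q',\rho^2)$ has leaf volume at least $\rho^{2d}/C$. It therefore contains a point $w'$ with $E(w')\le C\rho^{-5d/\theta}\cR$. Both $w$ and $w'$ are good, and Lemma~\ref{lem:step}(2) links them by a linear map at cost $\lesssim\rho^{-K-d-1}\cR$.

At each corner and at each end of the path, we now have two good points at distance at most $2\rho^2$. We link them by the second claim, with an affine map that is within $C\rho$ of a linear one. Composing these at most $2N_0+1$ links proves the result.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Step 1: a Euclidean lemma}

\begin{lemma}\label{lem:euclid}
Given $C_1,T_1,\tau>0$, there is $T_0$ with the following property. Let $G$ be locally integrable on a Euclidean space of dimension at most $d$. For each $v\in B_{T_0}$, let $A_v(c)=v+H_vc$ be an affine map with $\|H_v^{\pm1}\|\le C_1$. Then
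\[
\min_{b\in\R}|G-b|_{r,T_1}\le\tau\max_{T=1,\dots,T_0}T^{-d-2}|G|_{r-1,T}
+T_0\sup_{v\in B_{T_0}}|G\circ A_v-G|_{r,T_0}.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $G_n$, with $T_0=n$ and in a fixed dimension, for which the left-hand side equals $1$. For each $T$, the norms $|G_n|_{r-1,T}$ are eventually bounded. By the Arzel\`a--Ascoli theorem, a subsequence converges in every norm $|\cdot|_{r,T}$. The limit $G$ is a non-constant distribution.

For each $v$, pass to a further subsequence along which the maps $A_v$ converge. Their limit $A$ satisfies $A(0)=v$ and $G\circ A=G$. So the stabilizer of $G$ in the affine group acts transitively. It is closed, hence a Lie group, and the vector fields of its Lie algebra span the tangent space at every point. They all annihilate $G$. Therefore $dG=0$, a contradiction.
\end{proof}

\subsection{Step 2: proof of Proposition \ref{prop:poincare}}
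We keep the notation of Sections~\ref{sec:leaf} and~\ref{sec:transport}. By \eqref{eq:local} and Markov's inequality, there is a good point $o\in B(p,4)$ such that
\begin{equation}\label{eq:base}
\sum_{T=1}^mT^{-d-2}|G_o|_{r-1,T}\le C\Omega(m).
\end{equation}

We first compare every point with $o$. Given $z\in B(p,4)$, choose a good point $z'\in B(z,\rho)$ with $e(z,z')\le C\rho^{-d}E(z)$. Lemma~\ref{lem:near} and Proposition~\ref{prop:link} link $z$ to $o$ through $z'$, by an affine map with bounded coefficients. Recall that $\cT$ preserves integrals. By Lemma~\ref{lem:marginal} and \eqref{eq:T}, there is a constant $T_1$ such that, for every $b\in\R$,
\[
|g\circ\Psi_z-b|_{r,1}\le C|G_o-b|_{r,T_1}+C\rho^{-2K}(\cR+E(z)).
\]
Integrate over $z$ and use Lemma~\ref{lem:super}. For $\phi\in C_c^r(B(p,3))$, we obtain
\[
|\la g-b,\phi\ra|\le C\big(|G_o-b|_{r,T_1}+\rho^{-2K}\cR\big)\|\phi\|_{m,r}.
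\]
Since $\bar g(p)=0$, the choice $\phi=\varphi_p$ bounds $|b|$. Hence
\begin{equation}\label{eq:reduce}
|\la g,\phi\ra|\le C\big(\min_b|G_o-b|_{r,T_1}+\rho^{-2K}\cR\big)\|\phi\|_{m,r}.
\end{equation}

Next we show that $G_o$ is nearly constant. Given $v\in E_o^c$ with $|v|\le m/4$, choose a good point $z$ within $\rho^2$ of $\exp_o(\rho v)$. By Proposition~\ref{prop:link}, $o$ is linked to $z$ by a linear map, and $z$ is linked back to $o$ by $A_{z,o}$. Since $|A_{z,o}(0)-v|\le C\rho$, the point $o$ is linked to itself, at cost $C\rho^{-2K}\cR$, by a map
\[
A_v(c)=v+H_vc,\qquad\|H_v^{\pm1}\|\le C_1,
\]
where $C_1$ depends only on $F$.

Let $\tau>0$, let $T_0$ be given by Lemma~\ref{lem:euclid}, and let $m_1$ be large in terms of $T_0$. By \eqref{eq:T} and \eqref{eq:base},
\[
|G_o\circ A_v-G_o|_{r,T_0}\le C_\tau\big(\rho^{\theta/2}\Omega(m)+\rho^{-2K}\cR\big)\qquad\text{for }v\in B_{T_0}.
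\]
Moreover, $2K+d+3\le\beta$ and $\lambda^{k/8}\le\rho^{2\beta}$, so
\[
\rho^{-2K}\cR\le C\rho^{-\beta}\cN+C\rho^\beta\Omega(m).
\]
Lemma~\ref{lem:euclid}, together with \eqref{eq:base} and \eqref{eq:reduce}, now gives
\[
|\la g,\phi\ra|\le\Big(\big(C\tau+C_\tau\rho^{\theta/2}\big)\Omega(m)+C_\tau e^{\beta m}\cN\Big)\|\phi\|_{m,r}.
\]
This holds for every $m\ge m_1$. Choose $m_1$ so large that $C_\tau e^{-\theta m_1/2}\le\tau$. By the definition of $\Omega_p$,
\[
\Omega_p\le C\tau\sum_{d(q,p)\le D+2}\Omega_q+C_\tau e^{\beta m_1}\cN_p(g),
\]
where $C$ depends on neither $\tau$ nor $p$. Square this inequality and sum over $p$. By \eqref{eq:apriori}, $\sum_p\Omega_p^2$ is finite, so for small $\tau$ the first term on the right can be absorbed. Since $\omega_p(g)\le C\Omega_p$, Proposition~\ref{prop:poincare} follows.\qed

\subsection{Step 3: end of the proof}
Take finitely many pairs $(p,n)$ and, for each, an atom $a_{p,n}$ at $p$. Let $c_{p,n}=\la g,a_{p,n}\circ F^n\ra$. By Proposition~\ref{prop:mart},
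\[
\sum c_{p,n}^2=\Big\la g,\sum c_{p,n}\,a_{p,n}\circ F^n\Big\ra\le C\|g\|_2\Big(\sum c_{p,n}^2\Big)^{1/2}.
\]
Hence $\sum_{n,p}\cN_p(g\circ F^{-n})^2\le C\|g\|_2^2$, and Proposition~\ref{prop:poincare} gives \eqref{eq:energy}.

Now let $F$ be centered, and let $\phi=\chi\circ F-\chi$. For $g\in L^2$, put $\tilde g=\sum_p\bar g(p)\varphi_p$. Then
\[
\la\phi,g\ra=\la\phi,\tilde g\ra+\sum_p\la g-\bar g(p),\phi\varphi_p\ra .
\]
We have $\|\nabla\chi\|_2^2\le C\E(u)$ and $\|\nabla\tilde g\|_2^2\le C\E(\bar g)$. Since $F$ is bounded, we also have $\sum_p\|\phi\varphi_p\|_{C^r}^2\le C\E(u)$. Apply \eqref{eq:centered}, which extends to $\tilde g$ by density, and \eqref{eq:elem2} to the first term. Apply \eqref{eq:elem1} to the sum. With Proposition~\ref{prop:poincare}, we get
\[
|\la\phi,g\ra|\le C\E(u)^{1/2}\Big(\sum_p\cN_p(g)^2\Big)^{1/2}.
\]
The last factor is the supremum of $\la a,g\ra$ over the atomic functions $a$ of size $1$. By the Hahn--Banach theorem, $\phi$ lies in the closed convex hull, in $L^2$, of the atomic functions of size $C\E(u)^{1/2}$. The functional
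\[
a\longmapsto\Big\|\max_{n\le N}\Big|\sum_{i=0}^{n-1}a\circ F^i\Big|\Big\|_2
\]
is a continuous seminorm on $L^2$. By Proposition~\ref{prop:mart}, it is at most $C(N\E(u))^{1/2}$ on that convex hull. For $a=\phi$ the sum telescopes, and we obtain \eqref{eq:max}.\qed

\appendix

\section{Proofs of Lemmas \ref{lem:centered} and \ref{lem:open}}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:centered}}
For (1), write
\[
\chi\circ F\circ F'-\chi=\big((\chi\circ F)\circ F'-\chi\circ F\big)+(\chi\circ F-\chi)
\]
and use $\|\nabla(\chi\circ F)\|_2\le C\|\nabla\chi\|_2$.

For (2), let $F_t$ be the isotopy generated by $X_t$. By Stokes' theorem,
\[
\la\chi_1\circ F-\chi_1,\chi_2\ra=\int_0^1\la X_t\chi_1,\chi_2\circ F_t^{-1}\ra\,dt
=\pm\int_0^1\!\!\int_Md\chi_1\wedge d(\chi_2\circ F_t^{-1})\wedge\eta_t\,dt,
\]
and the Cauchy--Schwarz inequality gives \eqref{eq:centered}.

For (3), let $\hat\chi(t)$ be the average of $\chi$ over $M_0\times\{t\}$. The Poincar\'e inequality on $M_0$ gives $\|\chi-\hat\chi\|_2\le C\|\nabla\chi\|_2$. Since the displacement is bounded, $\|\hat\chi\circ F^{\pm1}-\hat\chi\|_2\le C\|\nabla\chi\|_2$. So it suffices to prove \eqref{eq:centered} for functions of $t$ alone. For these,
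\[
\la\chi_1\circ F-\chi_1,\chi_2\ra=\int\chi_1'(s)\,\la\one_{\{t>s\}}\circ F-\one_{\{t>s\}},\chi_2\ra\,ds .
\]
The difference of indicators is supported in $\{|t-s|\le C\}$ and has zero integral. The bracket is therefore at most $C\int_{|t-s|\le C}|\chi_2'|\,dt$ in absolute value, which gives \eqref{eq:centered}.\qed

\subsection{Proof of Lemma \ref{lem:open}}
The map $F_0$ is isometric along the center. By the persistence of partial hyperbolicity \cite{HPS}, there are $\lambda$ and $\Lambda$ such that, for every $\ep>0$, all maps $F$ close enough to $F_0$ have rates $(\lambda,\Lambda,\ep)$. Their local leaves are graphs that are uniformly close to those of $F_0$. Consequently, a compact continuous family of $su$-paths for $F_0$ is uniformly approximated by a continuous family for $F$ with the same starting points.

It remains to prove uniform accessibility, which we do by a degree argument as in \cite{GPS,KaKo}. In case (b), lift everything to the unit tangent bundle of the universal cover. There $F_0$ is accessible, because contact Anosov flows are locally accessible \cite{KaKo}. In both cases, $F_0$ is now accessible and commutes with a cocompact group of isometries.

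We first recall the Baire argument of \cite[\S9]{GHR1}. The points joined to a given point by at most $n$ legs of length at most $1$ form a compact set. For some $n$, this set contains a non-empty open set $U$. The points joined to $U$ by at most $n'$ legs of length less than $1$ form an open set, and these sets exhaust $M$. Hence the points of any compact set are joined to each other by $F_0$-paths with a bounded number of legs.

Let $\phi_t$ be the center flow, that is, the vertical translation or the geodesic flow. Some small $su$-quadrilateral for $F_0$ leads from a point $z$ to $\phi_\Delta z$, with $\Delta\ne0$. Otherwise each accessibility class would be a countable union of topological discs of codimension one. Shrinking the quadrilateral gives a continuous family of paths from $z$ to $\phi_{\Delta(s)}z$, with $\Delta(0)=0$ and $\Delta(1)=\Delta$. Append a short unstable leg and a short stable leg. We obtain a family of paths indexed by a $d$-dimensional cube. By local product structure, its endpoint map has degree $\pm1$ over a ball about $\phi_{\Delta/2}z$.

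For $F$ close to $F_0$, the approximating family still has non-zero degree over a smaller concentric ball $B$. So every point of $B$ is joined to $z$ by an $F$-path with six legs. Let $M'$ be the closed $10$-neighborhood of a compact fundamental domain. Every point of $M'$ is joined to the center of $B$ by a bounded $F_0$-path, and hence to some point of $B$ by a bounded $F$-path. Thus any two points of $M'$ are joined by an $F$-path with a bounded number of legs of bounded length. The conjugates of $F$ by the group of isometries are equally close to $F_0$, so the same holds in every translate of $M'$.\qed

\end{document}
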